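\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=magenta,linkcolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Hy}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Duality and Gr\"unbaum's covering problem]{Duality and Gr\"unbaum's covering problem in space forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

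\begin{abstract}
Bourgain and Lindenstrauss showed in 1991 that every set of diameter $1$ in $\R^n$ can be covered by $(\sqrt{3/2}+o(1))^n$ balls of diameter $1$. We show that the base $\sqrt{3/2}$ is not optimal: for an absolute constant $c>0$ and all large $n$, $(\sqrt{3/2}-c)^n$ balls suffice. The proof starts from the identities relating the quermassintegrals of a spherical convex body to those of its dual body. We obtain the same bound in the sphere and in hyperbolic space, uniformly in the diameter, and for Gallai's problem of piercing pairwise intersecting balls.
\end{abstract}
\maketitle

\section{Introduction}
Let $g_n$ be the smallest integer such that every set of diameter $1$ in $\R^n$ can be covered by $g_n$ closed balls of diameter $1$. The problem of estimating $g_n$ goes back to Gr\"unbaum \cite{Gru63}. By Jung's theorem \cite{Jung01}, a set of diameter $1$ lies in a ball of radius $1/\sqrt2$, and Rogers' covering theorem \cite{Rog63} then gives $g_n\le(\sqrt2+o(1))^n$. Danzer \cite{Dan65} discovered that $g_n$ grows exponentially, at least like $1.003^n$. This base was raised to $1.064$ by Bourgain and Lindenstrauss \cite{BL91} and to $2/\sqrt3$ by Arman, Bondarenko and Prymak \cite{ABP}. Symmetric configurations were recently studied by Arman, Bondarenko, Prymak and Radchenko \cite{ABPR26a}. To our knowledge, the following upper bound has not been improved exponentially since 1991.

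\begin{thmA}[Bourgain--Lindenstrauss \cite{BL91}]
As $n\to\infty$, we have $g_n\le(\sqrt{3/2}+o(1))^n$.
\end{thmA}

Our purpose is to decide whether $\sqrt{3/2}$ is the true base. We show that it is not, by means of duality in the sphere. The dual body of a convex body $K\subset\Sp^{n-1}$ is
\[
K^\ast=\{y\in\Sp^{n-1}:\ip xy\le0\text{ for all }x\in K\}.
\]
Let $U_k(K)$ be the $k$th quermassintegral of $K$ divided by that of a hemisphere. For smooth strictly convex $K$, the identities of Hu and Li \cite[Theorem 1.1]{HL22} take the form
\begin{align}\label{s1:HL}
U_k(K)+U_{n-2-k}(K^\ast)=1,\qquad k=0,\dots,n-2.
\end{align}
Hu and Li use them to carry inequalities from $K$ to $K^\ast$. We use them when $K$ has diameter at most $\pi/2$, which means exactly that $-K\subset K^\ast$. The sum of the identities then becomes an upper bound for the quermassintegrals of $K$ itself, see \S\ref{sec:2.2}. This bound limits the lifetime of a certain flow of measures on $K$, and it leads to our first result.

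\begin{thm}\label{thm-measure}
There is $\eta>0$ with the following property. Let $n\ge1/\eta$, and let $\mu$ be a probability measure on $\Sp^{n-1}$ whose support is finite and has diameter at most $\pi/2$. Then for some $e\in\Sp^{n-1}$,
\[
\mu\Big\{v:\ip ve\ge\frac1{\sqrt2}+\eta\Big\}\ge\Big(\frac23\Big)^{n/2}\exp(\eta n).
\]
\end{thm}

In the next four theorems, $c>0$ and $n_0$ are absolute constants.

\begin{thm}\label{thm-sphere}
For $n\ge n_0$, every set of diameter at most $\pi/2$ in $\Sp^{n-1}$ can be covered by at most $(\sqrt{3/2}-c)^n$ geodesic balls of radius $\pi/4-c$.
\end{thm}

The main application is an exponential improvement of Theorem A.

\begin{thm}\label{thm-euclid}
For $n\ge n_0$, every set of diameter at most $1$ in $\R^n$ can be covered by at most $(\sqrt{3/2}-c)^n$ balls of diameter $1-c$. In particular,
\[
\limsup_{n\to\infty}g_n^{1/n}<\sqrt{3/2}.
\]
\end{thm}

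\begin{rem}
Theorem \ref{thm-measure} is proved by contradiction. We do not compute $c$, and the value obtainable from our argument would be very small. The exact exponential rate of $g_n$ remains unknown.
\end{rem}

\begin{rem}
Theorem A also applies to Borsuk's problem, in which the pieces may be arbitrary sets of smaller diameter; see Kalai's survey \cite{Kal15}. Notes announcing an exponential improvement for Borsuk's problem are listed in the bibliography of \cite{ABPR26b}. A bound for that problem does not bound $g_n$, since a set of diameter less than $1$ may itself require exponentially many balls of diameter $1$.
\end{rem}

\begin{rem}\label{rem-codes}
Any improvement of Theorem A contains a statement about spherical codes. Let $Y\subset\Sp^{n-1}$ satisfy $|\ip xy|\le1/3$ for distinct $x,y\in Y$. The distances in $\sqrt{3/8}\,Y$ lie in $[1/\sqrt2,1]$, so a ball of diameter $1$ contains at most $2n$ of its points. Hence $|Y|\le2ng_n$. With Theorem A this gives the exponential rate $(3/2)^{n/2}$ of Rankin's bound \cite{Ran55}, which Sidelnikov \cite{Sid74} improved by using moments of inner products. We need an argument of the same kind. The additional difficulty is that a diameter condition restricts inner products from one side only.
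\end{rem}

The same estimate holds in the other space forms, with constants that do not depend on the diameter.

\begin{thm}\label{thm-spaceforms}
Let $n\ge n_0$, and let $X$ be a set of diameter $D$ in $\Sp^n$ with $0<D<\pi$, or in $\Hy^n$ with $0<D<\infty$. Then $X$ can be covered by at most $(\sqrt{3/2}-c)^n$ geodesic balls of radius $D/2$.
\end{thm}

A further application concerns Gallai's problem, which asks how many points are needed to pierce a family of pairwise intersecting balls.

\begin{thm}\label{thm-gallai}
Let $n\ge n_0$. For every finite family of pairwise intersecting closed balls in $\R^n$, of arbitrary positive radii, there is a set of at most $(\sqrt{3/2}-c)^n$ points which meets every ball of the family.
\end{thm}

\begin{rem}
The bound $(\sqrt{3/2}+o(1))^n$ for this problem was deduced from Theorem A by Arman, Bondarenko, Prymak and Radchenko \cite{ABPR25}, who also proved the lower bound $(2/\sqrt3-o(1))^n$. We follow their reduction.
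\end{rem}

Here is the plan of the paper. In \S\ref{sec:2}, we discuss caps, duality and the flow of measures. In \S\ref{sec:3}, we show that a measure whose inner products are at least $-1/3$ cannot be as evenly spread as the uniform measure on all caps of radius at least $\arccos(1/\sqrt3)$. In \S\ref{sec:4}, duality shows that a failure of Theorem \ref{thm-measure} would produce such measures, and Theorems \ref{thm-measure} and \ref{thm-sphere} follow. The applications are proved in \S\ref{sec:5}.

\section{Preliminaries}\label{sec:2}
All measures denoted by $\mu$ or $\nu$ are finitely supported probability measures on a unit sphere. When we consider a sequence of them in dimensions $n\to\infty$, we suppress the index of the sequence. The symbols $o(1)$ and $o(n)$ refer to that limit, with all other parameters fixed.

\subsection{Caps in the sphere}
For $0<a<1$, put
\[
M_\mu(a)=\max_{e\in\Sp^{n-1}}\mu\{v:\ip ve\ge a\}.
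\]
This is a nonincreasing function of $a$.

\begin{lem}\label{s2:lem-caps}
\begin{enumerate}[(i)]
\item Let $0<\rho<r$ and $a=\sqrt{r^2-\rho^2}$. Each cap $\{x\in r\Sp^{n-1}:\ip xe\ge a\}$, $|e|=1$, lies in a Euclidean ball of radius $\rho$. Conversely, the intersection of $r\Sp^{n-1}$ with any ball of radius $\rho$ lies in such a cap.
\item There is an absolute constant $C_0$ such that for $n\ge9$ and $0<a<a'<1$,
\[
M_\mu(a)\le C_0n^{5/2}\Big(\frac{1-a^2}{1-a'^2}\Big)^{n/2}M_\mu(a').
\]
\end{enumerate}
\end{lem}
\begin{proof}
On the cap, $|x-ae|^2\le r^2-a^2=\rho^2$. If $|x|=r$ and $|x-p|\le\rho$, then $p\neq0$ and $2\ip xp\ge a^2+|p|^2\ge2a|p|$. This proves (i). By Rogers' theorem \cite{Rog63}, for $n\ge9$ and $T>1$ a ball of radius $T$ in $\R^n$ can be covered by at most $C_0n^{5/2}T^n$ unit balls. Together with (i), this gives (ii).
\end{proof}

Let $\nu$ have the same support as $\mu$, and let $\ell(v)=\log(\nu(v)/\mu(v))$. We write $b(\nu)=\sum_v\nu(v)v$ for the barycenter, and $H(\nu)$ and $V(\nu)$ for the mean and the variance of $\ell$ under $\nu$. Thus $H(\nu)\ge0$ is the entropy of $\nu$ relative to $\mu$.

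\begin{lem}\label{s2:lem-entropy}
If $0<\e<|b(\nu)|$, then
\[
-\log M_\mu(|b(\nu)|-\e)\le H(\nu)+\sqrt{2V(\nu)/\e}+\log(2/\e).
\]
\end{lem}
\begin{proof}
Let $b=b(\nu)$ and $\Sigma=\{v:\ip v{b/|b|}\ge|b|-\e\}$. Then $|b|\le\nu(\Sigma)+|b|-\e$, so $\nu(\Sigma)\ge\e$. Put $L=H(\nu)+\sqrt{2V(\nu)/\e}$. Chebyshev's inequality gives $\nu\{\ell>L\}\le\e/2$. Hence
\[
\mu(\Sigma)\ge\exp(-L)\,\nu(\Sigma\cap\{\ell\le L\})\ge\frac\e2\exp(-L).\qedhere
\]
\end{proof}

\subsection{Duality}\label{sec:2.2}
Let $C\subset\R^n$ be a closed convex cone, and let $C^\ast=\{y:\ip xy\le0\text{ for all }x\in C\}$ be its dual cone. The nearest point projection $\Pi_C$ is $1$-Lipschitz and satisfies
\begin{align}\label{s2:support}
|\Pi_Cz|=\max\{\ip xz:x\in C,\ |x|\le1\}.
\end{align}
The \emph{statistical dimension} of $C$ is $\delta(C)=\E|\Pi_C\xi|^2$, where $\xi$ is a standard Gaussian vector in $\R^n$; see \cite{ALMT14}. By Moreau's theorem \cite{Mor62}, $z=\Pi_Cz+\Pi_{C^\ast}z$ is an orthogonal decomposition for every $z$. This gives the known identity
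\begin{align}\label{s2:identity}
\delta(C)+\delta(C^\ast)=n.
\end{align}

\begin{rem}
If $C$ is the cone over a convex body $K\subset\Sp^{n-1}$, the Crofton and Gauss--Bonnet formulas \cite[\S5]{ALMT14} give $\delta(C)=\frac12+\sum_{k=0}^{n-2}U_k(K)$. So \eqref{s2:identity} is the sum of the identities \eqref{s1:HL}. We use only the form \eqref{s2:identity}, which needs no smoothness.
\end{rem}

\begin{lem}\label{s2:lem-dual}
Let $C$ be the convex cone generated by a finite subset of $\Sp^{n-1}$ of diameter at most $\pi/2$. For a standard Brownian motion $B_t$ in $\R^n$ and $t>0$,
\[
\E|\Pi_CB_t|\le\sqrt{nt/2},\qquad\operatorname{Var}|\Pi_CB_t|\le t.
\]
\end{lem}
\begin{proof}
The diameter condition gives $-C\subset C^\ast$. By \eqref{s2:support}, $\delta(C)=\delta(-C)\le\delta(C^\ast)$, and so $\delta(C)\le n/2$ by \eqref{s2:identity}. This implies the first inequality. The second is the Gaussian Poincar\'e inequality for the $1$-Lipschitz function $|\Pi_Cz|$.
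\end{proof}

\subsection{A flow of measures}\label{sec:2.3}
We use Eldan's stochastic localization \cite{Eld13}, with a change of time. The idea of using it to reduce variance at a controlled cost in entropy is also due to Eldan \cite{Eld20}.

Fix $\mu$ on $\Sp^{n-1}$ with $|b(\mu)|^2<1/2$. For $\theta\in\R^n$, let $\mu^\theta$ be the probability measure proportional to $\exp(\ip\theta v)\mu(v)$, and set
\[
\sigma(\theta)=\frac{\sqrt n}{\max\{1-|b(\mu^\theta)|^2,\,1/2\}}.
\]
The equation
\[
d\theta_t=\sigma(\theta_t)\,dB_t+\sigma(\theta_t)^2\,b(\mu^{\theta_t})\,dt,\qquad\theta_0=0,
\]
has bounded Lipschitz coefficients. It therefore has a global solution adapted to the Brownian filtration $(\F_t)$. Write $\mu_t=\mu^{\theta_t}$ and $\sigma_t=\sigma(\theta_t)$. Let $b_t,H_t,V_t$ be the values of $b,H,V$ at $\mu_t$, let $A_t$ be the covariance matrix of $\mu_t$, and put
\[
q_t=|b_t|^2=1-\tr A_t,\qquad\tau=\inf\{t:q_t=1/2\}.
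\]
For $t\le\tau$ we have
\begin{align}\label{s2:speed}
\sigma_t\tr A_t=\sqrt n,\qquad\omega_t:=\sigma_t^2\tr(A_t^2)\ge\frac{(\sigma_t\tr A_t)^2}{n}=1.
\end{align}

\begin{lem}\label{s2:lem-flow}
\begin{enumerate}[(i)]
\item The process $\ip{b_{t\wedge\tau}}{B_t}-\sqrt n\,(t\wedge\tau)$ is a martingale.
\item We have $\E\tau\le1/2$ and $\Pb(\tau>k)\le2^{-k}$ for $k=0,1,\dots$. Moreover,
\begin{align}\label{s2:remaining}
\frac12-q_{t\wedge\tau}=\E\Big[\int_{t\wedge\tau}^\tau\omega_s\,ds\,\Big|\,\F_t\Big].
\end{align}
\item For every stopping time $T\le\tau$,
\[
\E H_T=\frac n2\,\E\int_0^T\frac{dt}{1-q_t},\qquad\E V_T\le2n.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Let $\ell_t(v)=\log(\mu_t(v)/\mu(v))$. As a function of $\theta$, it has gradient $v-b_t$ and Hessian $-A_t$. Since $|v|=1$, we have $\ip{v-b_t}{b_t}-\frac12\tr A_t=-\frac12|v-b_t|^2$. It\^o's formula gives
\begin{equation}\label{s2:evolution}
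\begin{split}
d\ell_t(v)&=\sigma_t\ip{v-b_t}{dB_t}-\tfrac12\sigma_t^2|v-b_t|^2dt,\\
d\mu_t(v)&=\sigma_t\mu_t(v)\ip{v-b_t}{dB_t}.
\end{split}
\end{equation}
Hence $db_t=\sigma_tA_t\,dB_t$, and (i) follows from \eqref{s2:speed}.

The drift of $q_t$ is $\omega_t$, so $\E(t\wedge\tau)\le\E q_{t\wedge\tau}\le1/2$. Thus $\E\tau\le1/2$ and $q_\tau=1/2$ almost surely, and optional stopping gives \eqref{s2:remaining}. In particular $\E[(\tau-k)_+|\F_k]\le1/2$. By Markov's inequality, $\Pb(\tau>k+1)\le\frac12\Pb(\tau>k)$. This proves (ii).

By \eqref{s2:evolution}, the drift of $H_t=\sum_v\mu_t(v)\ell_t(v)$ is $\frac12\sigma_t^2\tr A_t$, which equals $n/(2(1-q_t))$ for $t\le\tau$. Its martingale part has a bounded integrand, so the formula for $\E H_T$ follows. Finally, put $Z_t(v)=\ip{\theta_t}v-\int_0^t\sigma_s^2ds$. Then
\[
dZ_t(v)=\sigma_t\ip v{dB_t}-\sigma_t^2\ip v{v-b_t}dt.
\]
By \eqref{s2:evolution}, the drift of $\mu_t(v)Z_t(v)^2$ is $\sigma_t^2\mu_t(v)$, because the two terms containing $\ip v{v-b_t}$ cancel. Since $\ell_t(v)-Z_t(v)$ does not depend on $v$, localization and Fatou's lemma give
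\[
\E V_T\le\E\sum_v\mu_T(v)Z_T(v)^2\le\E\int_0^T\sigma_t^2dt\le4n\,\E\tau\le2n.\qedhere
\]
\end{proof}

\section{Moments of inner products}\label{sec:3}
Let $\nu$ be a measure on $\Sp^{n-1}$, $n\ge3$, and let $S=\ip xy$, where $x,y$ are independent with law $\nu$. Let $T_N$ be the first coordinate of a uniform point of $\Sp^{N-1}$. Its density is proportional to $(1-s^2)^{(N-3)/2}$. For an integer $m\ge2$, we compare $\nu$ with the uniform measure through the rational function
\[
Q(\lambda)=\frac{\E(1+\lambda S)^m}{\E(1+\lambda T_n)^m},\qquad\lambda\in\mathbb C.
\]
Note that $Q(0)=1$. For even $m$, Sidelnikov's inequality \cite{Sid74} says that $Q(\infty)\ge1$. We shall instead bound $Q$ on a complex neighborhood of a real interval.

For $0\le k\le m$, put $G_k(\lambda)=\E(1+\lambda T_{n+2k})^{m-k}$. Then $G_m=G_{m-1}=1$.

\begin{lem}\label{s3:lem-expansion}
There are numbers $a_k\ge0$, independent of $\lambda$, such that
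\begin{align}\label{s3:expansion}
Q(\lambda)=\sum_{k=0}^ma_k\,\frac{\lambda^kG_k(\lambda)}{G_0(\lambda)}.
\end{align}
For $0\le k\le m-2$, we have
\begin{align}\label{s3:recurrence}
G_k=G_{k+1}+\beta_k\lambda^2G_{k+2},\qquad\beta_k=\frac{(m-k-1)(n+m+k)}{(n+2k)(n+2k+2)}.
\end{align}
\end{lem}
\begin{proof}
Let $P_k$ be the orthogonal polynomials for the law of $T_n$, with $P_k(1)=1$. By Rodrigues' formula and $k$ integrations by parts, the coefficient of $P_k$ in a polynomial $f$ is $\E f^{(k)}(T_{n+2k})$ times a positive number depending only on $n$ and $k$. Thus
\[
(1+\lambda s)^m=\sum_{k=0}^mc_k\lambda^kG_k(\lambda)P_k(s),\qquad c_k>0.
\]
The kernels $P_k(\ip xy)$ are positive semidefinite \cite{Sch42}, so $a_k=c_k\E P_k(S)\ge0$. This proves \eqref{s3:expansion}.

Put $N=n+2k$ and $p=m-k$. The three terms in \eqref{s3:recurrence} are even polynomials, and the constant terms agree. Recall that $\E T_N^{2i}=(2i-1)!!/(N(N+2)\cdots(N+2i-2))$. For $i\ge1$, the coefficients of $\lambda^{2i}$ in the three terms are therefore $p(N+2i)$, $N(p-2i)$ and $2i(N+p)$, each multiplied by
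\[
\frac{(p-1)(p-2)\cdots(p-2i+1)}{2^i\,i!\,N(N+2)\cdots(N+2i)}.
\]
The first of the three numbers is the sum of the other two.
\end{proof}

\begin{lem}\label{s3:lem-complex}
Let $0<\Lambda<\Lambda'$. There is an open rectangle $\Omega\subset\mathbb C$ containing $[-\Lambda,\Lambda]$, depending only on $\Lambda$ and $\Lambda'$, with the following property. For all sufficiently large $n$, all $2\le m\le n/2$ and all $\nu$, the function $Q$ is holomorphic in $\Omega$ and
\[
|Q(\lambda)|\le Q(\Lambda'),\qquad\lambda\in\Omega.
\]
\end{lem}
\begin{proof}
Let $\mathcal R=\{\lambda:|\operatorname{Re}\lambda|\le\Lambda',\ |\operatorname{Im}\lambda|\le1/4\}$. For $(\beta,\lambda)\in[0,1]\times\mathcal R$, the number $1+4\beta\lambda^2$ has positive real part. Let $w$ be its principal square root, and put
\[
\rho(\beta,\lambda)=\frac2{1+w},\qquad\Phi_{\beta,\lambda}(\zeta)=\frac1{1+\beta\lambda^2\zeta}.
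\]
Then $\rho=\rho(\beta,\lambda)$ is a fixed point of $\Phi_{\beta,\lambda}$. The derivative there is $(1-w)/(1+w)$, which has modulus less than $1$. By compactness, there are $r>0$ and $0<\alpha<1$, independent of $(\beta,\lambda)$, such that
\begin{align}\label{s3:contraction}
1+\beta\lambda^2\zeta\ne0\quad\text{and}\quad|\Phi_{\beta,\lambda}(\zeta)-\rho|\le\alpha|\zeta-\rho|\qquad\text{if }|\zeta-\rho|\le r.
\end{align}

Define $\beta_k$ by \eqref{s3:recurrence} for $0\le k\le m-1$, so that $\beta_{m-1}=0$. Since $m\le n/2$, we have $\beta_k\in[0,1]$ and $|\beta_k-\beta_{k+1}|=O(1/n)$ uniformly. Hence $|\rho(\beta_k,\lambda)-\rho(\beta_{k+1},\lambda)|\le L/n$ on $\mathcal R$, where $L$ depends only on $\Lambda'$. Assume that $L/((1-\alpha)n)\le r$. We claim that $G_k$ has no zero in $\mathcal R$ and that $\rho_k=G_{k+1}/G_k$ satisfies
\begin{align}\label{s3:approx}
|\rho_k(\lambda)-\rho(\beta_k,\lambda)|\le\frac{\alpha L}{(1-\alpha)n},\qquad\lambda\in\mathcal R,\quad0\le k\le m-1.
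\end{align}
For $k=m-1$ the left side is zero. If the claim holds for $k+1$, then
\[
|\rho_{k+1}(\lambda)-\rho(\beta_k,\lambda)|\le\frac{L}{(1-\alpha)n}\le r.
\]
By \eqref{s3:recurrence} and \eqref{s3:contraction}, $G_k=G_{k+1}(1+\beta_k\lambda^2\rho_{k+1})\neq0$, and $\rho_k=\Phi_{\beta_k,\lambda}(\rho_{k+1})$ satisfies \eqref{s3:approx}. The claim follows by downward induction.

For real $\lambda\ne0$, the quantity
\[
|\lambda\rho(\beta,\lambda)|=\frac2{|\lambda|^{-1}+\sqrt{\lambda^{-2}+4\beta}}
\]
is strictly increasing in $|\lambda|$. By compactness, there are $\e>0$ and an open rectangle $\Omega$ with $[-\Lambda,\Lambda]\subset\Omega\subset\mathcal R$ such that $|\lambda\rho(\beta,\lambda)|\le\Lambda'\rho(\beta,\Lambda')-\e$ on $[0,1]\times\Omega$. For large $n$, \eqref{s3:approx} then gives $|\lambda\rho_k(\lambda)|\le\Lambda'\rho_k(\Lambda')$ for all $k$ and all $\lambda\in\Omega$. Since $\lambda^kG_k/G_0=\prod_{i<k}\lambda\rho_i$, the assertion follows from \eqref{s3:expansion} and $a_k\ge0$.
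\end{proof}

We can now prove the one-sided estimate mentioned in Remark \ref{rem-codes}.

\begin{prop}\label{s3:prop}
There is no sequence of measures $\nu$ on $\Sp^{n-1}$, with $n\to\infty$, which satisfies both of the following conditions:
\begin{enumerate}[(a)]
\item $\min\{\ip xy:x,y\in\operatorname{supp}\nu\}\ge-\frac13-o(1)$;
\item $M_\nu(s)\le(1-s^2)^{n/2}\exp(o(n))$ for each fixed $s\in(0,1/\sqrt3]$.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose that such a sequence exists.

\emph{Step 1: choice of parameters.} For $\kappa>0$ and $z\ge0$, put
\[
\phi_z(s)=\kappa\log(s+z)+\tfrac12\log(1-s^2),\qquad\psi(z)=\max_{0\le s<1}\phi_z(s).
\]
The function $\psi$ is continuous and strictly increasing. For $\kappa=1/8$ we have
\[
\exp\big(2\phi_0(1/3)\big)=\tfrac89\,3^{-1/4}>\tfrac23,
\]
because $4^4=256>243=3^5$. By continuity, we can fix $\kappa\in(1/8,1/4)$, and then $z_0\in(0,1/3)$, such that
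\begin{align}\label{s3:parameters}
\psi(z)>\kappa\log(1+z)+\tfrac12\log\tfrac23\quad(0\le z\le z_0),\qquad\phi_{z_0}'(1/3)=\frac\kappa{1/3+z_0}-\frac38>0.
\end{align}
Take the even integer $m=2\lfloor\kappa n/2\rfloor$ in the definition of $Q$. Since $T_n$ is symmetric,
\begin{align}\label{s3:Q-real}
Q(\pm1/z)=\frac{\E(S\pm z)^m}{\E(T_n+z)^m}\ge0,\qquad z>0.
\end{align}
The denominator is a polynomial in $z$ with nonnegative coefficients. Integrating near the maximum point of $\phi_z$, we obtain
\begin{align}\label{s3:denominator}
\E(T_n+z)^m\ge\exp(n\psi(z)-o(n)).
\end{align}

\emph{Step 2: bounds on the real axis.} Let $J(s)=\frac12\log\max\{1-s^2,2/3\}$. Conditioning on $y$ and using (b) and the monotonicity of $M_\nu$, we get $\Pb(|S|\ge s)\le\exp(nJ(s)+o(n))$ for each $s\in[0,1]$. Split $[0,u]$ into finitely many intervals, apply this bound at their left endpoints, and let the mesh tend to zero. This gives
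\begin{align}\label{s3:laplace}
\limsup\frac1n\log\E\big[(|S|+z)^m;\,|S|\le u\big]\le\max_{0\le s\le u}\big(\kappa\log(s+z)+J(s)\big)
\end{align}
for $z>0$ and $0<u\le1$. If $u=1$ and $z\le z_0$, the right side equals $\psi(z)$ by \eqref{s3:parameters}. Therefore
\begin{align}\label{s3:upper}
Q(1/z)\le\exp(o(n))\qquad\text{for each }z\in(0,z_0].
\end{align}

We next consider $Q(-1/z)$. Since $\phi_{z_0}$ is concave and $\phi_{z_0}'(1/3)>0$, there is $u\in(1/3,1/\sqrt3)$ with $\max_{[0,u]}\phi_{z_0}<\psi(z_0)$. Choose $\gamma>0$ such that
\[
\max\Big\{\psi(z_0/2),\ \max_{[0,u]}\phi_{z_0}\Big\}\le\psi(z_0)-3\gamma,
\]
and then $z_1\in(0,z_0)$ with $\psi(z_1)\ge\psi(z_0)-\gamma$. Let $z\in[z_1,z_0]$. If $S\ge z$, then $|S-z|\le|S|$. If $S<z$, then (a) gives $|S|\le u$ for large $n$. Hence \eqref{s3:laplace} yields
\[
\E(S-z)^m\le\E(|S|+z_0/2)^m+\E\big[(|S|+z_0)^m;\,|S|\le u\big]\le\exp\big(n(\psi(z_0)-3\gamma)+o(n)\big).
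\]
The denominator in \eqref{s3:Q-real} is at least its value at $z_1$. By \eqref{s3:denominator}, for large $n$,
\begin{align}\label{s3:small}
|Q|\le\exp(-\gamma n)\qquad\text{on }I=[-1/z_1,-1/z_0].
\end{align}

\emph{Step 3: propagation to the origin.} Apply Lemma \ref{s3:lem-complex} with $\Lambda=1/z_1$ and $\Lambda'=2/z_1$. By \eqref{s3:upper}, $Q$ is holomorphic and bounded by $\exp(o(n))$ on a fixed rectangle $\Omega$ containing $I$ and $0$. Let $\vartheta\in(0,1)$ be the harmonic measure of $I$ at $0$ in the domain $\Omega\setminus I$. The two-constants theorem \cite[\S4.3]{Ran95} and \eqref{s3:small} give
\[
1=|Q(0)|\le\Big(\sup_I|Q|\Big)^{\vartheta}\Big(\sup_\Omega|Q|\Big)^{1-\vartheta}\le\exp(-\vartheta\gamma n+o(n)).
\]
This is false for large $n$.
\end{proof}

\section{Proofs of Theorem \ref{thm-measure} and Theorem \ref{thm-sphere}}\label{sec:4}
The bound $\E\tau\le1/2$ of Lemma \ref{s2:lem-flow} holds for every initial measure. Under the diameter condition, duality halves it.

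\begin{lem}\label{s4:lem-time}
Consider a sequence of measures $\mu$ on $\Sp^{n-1}$, with $n\to\infty$, whose supports have diameter at most $\pi/2$ and which satisfy $|b(\mu)|^2<1/2$. For the flow of \S\ref{sec:2.3}, we have $\E\tau\le\frac14+o(1)$. For each fixed $t>0$,
\begin{align}\label{s4:entropy}
\frac2n\E H_\tau\le\log\frac32-t\Big(\frac14-\E q_{t\wedge\tau}\Big)+o(1).
\end{align}
\end{lem}
\begin{proof}
Let $C$ be the convex cone generated by the support of $\mu$. Fix $h>0$ and consider the stopping time $\tau'=h\lceil\tau/h\rceil$. Since $\E\tau'<\infty$, the martingale $B_{s\wedge\tau'}$ is bounded in $L^2$, so we may stop at $\tau'$ in Lemma \ref{s2:lem-flow}(i). As $b_\tau\in C$ and $|b_\tau|=1/\sqrt2$, \eqref{s2:support} gives
\[
\sqrt n\,\E\tau=\E\ip{b_\tau}{B_{\tau'}}\le\frac1{\sqrt2}\E|\Pi_CB_{\tau'}|.
\]
On the event $\tau'=ih$, write $|\Pi_CB_{ih}|$ as its mean plus its deviation from the mean. Lemma \ref{s2:lem-dual} and the Cauchy--Schwarz inequality yield
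\[
\E|\Pi_CB_{\tau'}|\le\sqrt{n/2}\;\E\sqrt{\tau'}+\sum_{i\ge1}\sqrt{ih\,\Pb(\tau'=ih)}.
\]
By the tail bound in Lemma \ref{s2:lem-flow}(ii), the last sum is at most a constant $C_h$ depending only on $h$. Thus
\[
\E\tau\le\frac12\sqrt{\E\tau+h}+\frac{C_h}{\sqrt{2n}}.
\]
Letting $n\to\infty$ and then $h\to0$, we obtain $\limsup\E\tau\le1/4$.

Next, put $r_s=\E[(\tau-s)_+|\F_s]$. By \eqref{s2:speed} and \eqref{s2:remaining},
\[
\Delta_s:=\frac12-q_{s\wedge\tau}-r_s=\E\Big[\int_{s\wedge\tau}^\tau(\omega_u-1)\,du\,\Big|\,\F_s\Big]\ge0.
\]
The variable $\Delta_s$ vanishes on $\{\tau\le s\}$, and $\E\Delta_s$ is nonincreasing in $s$. On $\{\tau>s\}$, we have $\frac12+r_s\le\frac12+r_s+\Delta_s=1-q_s\le1$. On this event, the conditional Jensen inequality therefore gives
\[
\frac1{1-q_s}\le\frac1{\frac12+r_s}-\Delta_s\le\E\Big[\frac1{\frac12+(\tau-s)_+}\,\Big|\,\F_s\Big]-\Delta_s.
\]
Take expectations over $\{\tau>s\}$ and integrate in $s$. By Lemma \ref{s2:lem-flow}(iii),
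\[
\frac2n\E H_\tau\le\E\log(1+2\tau)-\int_0^\infty\E\Delta_s\,ds\le\log(1+2\E\tau)-t\,\E\Delta_t.
\]
Since $\E\Delta_t\ge\frac12-\E q_{t\wedge\tau}-\E\tau$, the bound for $\E\tau$ gives \eqref{s4:entropy}.
\end{proof}

The term $\log\frac32$ in \eqref{s4:entropy} corresponds to the base in Theorem A. The second term forces a nearly extremal measure to put substantial mass in a cap of radius close to $\pi/3$.

\begin{lem}\label{s4:lem-rigidity}
Consider a sequence of measures $\mu$ on $\Sp^{n-1}$, with $n\to\infty$, whose supports have diameter at most $\pi/2$. Assume that $M_\mu(a)\le(2/3)^{n/2}\exp(o(n))$ for each $a\in(1/\sqrt2,1)$. Then
\begin{align}
M_\mu(a)&\le\Big(\frac{4(1-a^2)}3\Big)^{n/2}\exp(o(n))&&\text{for each }a\in(0,1/\sqrt2],\label{s4:upper}\\
M_\mu(a)&\ge\exp(-o(n))&&\text{for each }a\in(0,1/2).\label{s4:lower}
\end{align}
\end{lem}
\begin{proof}
The bound \eqref{s4:upper} follows from Lemma \ref{s2:lem-caps}(ii) by letting $a'$ decrease to $1/\sqrt2$.

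If $|b(\mu)|^2\ge1/2$, then Lemma \ref{s2:lem-entropy} with $\nu=\mu$ and $\e=1/10$ gives $M_\mu(3/5)\ge1/20$. For large $n$ this contradicts \eqref{s4:upper}. So we may assume $|b(\mu)|^2<1/2$ and run the flow.

Let $0<\e<1/4$. Apply Lemma \ref{s2:lem-entropy} to $\mu_\tau$ and take expectations. Since $\E V_\tau\le2n$,
\[
-\log M_\mu(1/\sqrt2-\e)\le\E H_\tau+2\sqrt{n/\e}+\log(2/\e).
\]
Using \eqref{s4:upper} and letting $\e\to0$, we find $\liminf\frac2n\E H_\tau\ge\log\frac32$. By \eqref{s4:entropy}, it follows that
\[
\liminf\E q_{t\wedge\tau}\ge\frac14\qquad\text{for each }t>0.
\]

Fix $t>0$ and $0<\e<1/4$, and let $\mathcal E$ be the event $|b_{t\wedge\tau}|\ge\frac12-\e$. Since $\E q_{t\wedge\tau}\le(\frac12-\e)^2+\frac12\Pb(\mathcal E)$, we have $\Pb(\mathcal E)\ge\e$ for large $n$. On $\mathcal E$, Lemma \ref{s2:lem-entropy} gives
\[
-\log M_\mu(\tfrac12-2\e)\le H_{t\wedge\tau}+\sqrt{2V_{t\wedge\tau}/\e}+\log(2/\e).
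\]
Both sides are nonnegative everywhere. By Lemma \ref{s2:lem-flow}(iii), $\E H_{t\wedge\tau}\le nt$ and $\E V_{t\wedge\tau}\le2n$. Hence
\[
-\e\log M_\mu(\tfrac12-2\e)\le nt+o(n).
\]
As $t>0$ is arbitrary, \eqref{s4:lower} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-measure}]
Suppose that the assertion fails for $\eta=1/j$, for every $j\ge4$. The counterexamples form a sequence as in Lemma \ref{s4:lem-rigidity}. For each small fixed $\e>0$, \eqref{s4:lower} gives $M_\mu(\frac12-\e)\ge\exp(-o(n))$, while \eqref{s4:upper} shows that $M_\mu(\frac12+\e)$ is exponentially small. By a diagonal argument, there are unit vectors $e=e_j$ and numbers $\e_j\to0$ such that the zones
\[
\mathcal Z=\big\{v\in\Sp^{n-1}:|\ip ve-\tfrac12|\le\e_j\big\}
\]
satisfy $\mu(\mathcal Z)\ge\exp(-o(n))$.

For $v\in\mathcal Z$, let $x(v)$ be the normalized orthogonal projection of $v$ to $e^\perp$. Uniformly on $\mathcal Z$,
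\begin{align}\label{s4:zone}
v=\frac12e+\frac{\sqrt3}2x(v)+o(1).
\end{align}
Let $\nu$ be the image of $\mu(\cdot\,|\,\mathcal Z)$ under $v\mapsto x(v)$. It is a measure on the unit sphere of $e^\perp\cong\R^{n-1}$. Since $\ip v{v'}\ge0$ on the support of $\mu$, \eqref{s4:zone} shows that $\nu$ satisfies condition (a) of Proposition \ref{s3:prop}.

To check (b), fix $s\in(0,1/\sqrt3]$ and put $a=\frac12\sqrt{1+3s^2}\le1/\sqrt2$. For a unit vector $u\perp e$, the vector $e'=(e+\sqrt3\,su)/(2a)$ is a unit vector. By \eqref{s4:zone}, the inequality $\ip{x(v)}u\ge s$ implies $\ip v{e'}\ge a-o(1)$. Hence, for every small fixed $\e>0$ and large $n$,
\[
M_\nu(s)\le\frac{M_\mu(a-\e)}{\mu(\mathcal Z)}.
\]
Apply \eqref{s4:upper} and let $\e\to0$. Since $\frac43(1-a^2)=1-s^2$, we obtain (b). This contradicts Proposition \ref{s3:prop}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sphere}]
Let $\eta$ be as in Theorem \ref{thm-measure}, and put $p=(2/3)^{n/2}\exp(\eta n)$. Let $X\subset\Sp^{n-1}$ be nonempty with diameter at most $\pi/2$. Choose a maximal subset $F\subset X$ which is $\eta/2$-separated in the Euclidean metric. Comparing volumes gives $|F|\le(1+4/\eta)^n$.

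Apply Theorem \ref{thm-measure} repeatedly to the uniform measure on the points of $F$ that are not yet covered. Each step gives a cap $\{\ip ve\ge1/\sqrt2+\eta\}$ containing at least the fraction $p$ of these points. After $k$ steps at most $|F|\exp(-pk)$ points remain. So $F$ is covered by at most
\[
1+p^{-1}n\log(1+4/\eta)
\]
caps. The caps $\{\ip ve\ge1/\sqrt2+\eta/2\}$ with the same centers cover $X$. Their radius is a constant less than $\pi/4$, and their number is at most $(\sqrt{3/2}-c)^n$ if $c$ is small and $n$ is large.
\end{proof}

\section{Proofs of Theorems \ref{thm-euclid}--\ref{thm-gallai}}\label{sec:5}
In each proof below, we multiply a bound $(\sqrt{3/2}-c)^n$ by a factor at most polynomial in $n$. That factor is absorbed by decreasing $c$ and increasing $n_0$. We use the fact that the nearest point projection onto a ball of $\R^n$ or $\Hy^n$ does not increase distances, together with the following forms of Jung's theorem.

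\begin{lem}\label{s5:lem-jung}
Let $X$ be a set of diameter at most $D$.
\begin{enumerate}[(i)]
\item \cite{Jung01} If $X\subset\R^n$, then $X$ lies in a ball of radius $D/\sqrt2$.
\item \cite{Dek95} If $X\subset\Hy^n$, then $X$ lies in a ball of radius $R$, where $\sinh R=\sqrt2\sinh(D/2)$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm-euclid}]
Let $c$ be as in Theorem \ref{thm-sphere}, and define $\alpha\in(0,1)$ by $1-\alpha=\sqrt2\sin(\pi/4-c)$. First let $Y\subset\R^n$ have diameter at most $1$ and lie on the sphere $\{|y|=r\}$, where $0\le r\le1/\sqrt2$. The map
\[
y\mapsto v(y)=\big(\sqrt2\,y,\sqrt{1-2r^2}\big)\in\Sp^n
\]
satisfies $\ip{v(y)}{v(y')}=1-|y-y'|^2\ge0$. By Theorem \ref{thm-sphere} and Lemma \ref{s2:lem-caps}(i), $v(Y)$ is covered by at most $(\sqrt{3/2}-c)^{n+1}$ Euclidean balls of radius $\sin(\pi/4-c)$. Projecting to $\R^n$ and rescaling, we cover $Y$ by the same number of balls of radius $(1-\alpha)/2$.

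Now let $X$ be any set of diameter at most $1$. By Lemma \ref{s5:lem-jung}(i), we may assume that $|x|\le1/\sqrt2$ on $X$. Cover this ball by at most $1+4/\alpha$ shells $\{r\le|x|\le r+\alpha/4\}$ with $0\le r\le1/\sqrt2$. Project the part of $X$ in one shell onto the ball $\{|x|\le r\}$. The image is a set $Y$ as above, and each point moves by at most $\alpha/4$. So this part of $X$ is covered by at most $(\sqrt{3/2}-c)^{n+1}$ balls of diameter $1-\alpha/2$. Summing over the shells gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-spaceforms}]
Let $c$ be as in Theorem \ref{thm-euclid}. A set of diameter $D<\pi$ in $\Sp^n$ has Euclidean diameter $2\sin(D/2)$ in $\R^{n+1}$. It is therefore covered by at most $(\sqrt{3/2}-c)^{n+1}$ Euclidean balls of radius $\sin(D/2)<1$. By Lemma \ref{s2:lem-caps}(i), each of them meets $\Sp^n$ inside a geodesic ball of radius $D/2$.

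Next let $X\subset\Hy^n$. We use the hyperboloid model, in which a point at distance $r$ from the origin is $x=(\cosh r,\bar x)$ with $\bar x\in\R^n$ and $|\bar x|=\sinh r$. By Lemma \ref{s5:lem-jung}(ii), we may assume that $X$ lies in the ball of radius $R$ about the origin. Put
\[
h=c\tanh(D/2),\qquad\rho=(1-c)\sinh(D/2).
\]
The convexity of $\sinh$ on $[0,\infty)$ gives
\[
R-D/2\le(\sqrt2-1)\tanh(D/2),\qquad\rho\le\sinh(D/2-h).
\]
Hence $X$ is covered by the ball of radius $D/2$ about the origin and at most $1+1/c$ shells with radii $r$ and $r+h$, where $r\ge D/2$.

Project the part of $X$ in one shell to the inner sphere of that shell. The image $Y$ has diameter at most $D$, and each point moves by at most $h$. On this sphere, $|\bar x-\bar y|=2\sinh(\dist(x,y)/2)$. By Theorem \ref{thm-euclid}, the set $\{\bar x:x\in Y\}$ is covered by at most $(\sqrt{3/2}-c)^n$ Euclidean balls of radius $\rho<\sinh r$. By Lemma \ref{s2:lem-caps}(i), the points in one such ball satisfy $\ip{\bar x}e\ge a$ for some unit vector $e$, where $a=\sqrt{\sinh^2r-\rho^2}$. The point $p=(\cosh r,ae)/\sqrt{1+\rho^2}$ belongs to $\Hy^n$, and for these points
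\[
\cosh\dist(x,p)=\frac{\cosh^2r-a\ip{\bar x}e}{\sqrt{1+\rho^2}}\le\sqrt{1+\rho^2}\le\cosh(D/2-h).
\]
The balls of radius $D/2$ about the points $p$ therefore cover the part of $X$ in the shell. Since the number of shells is bounded independently of $D$ and $n$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-gallai}]
Let $c$ be as in Theorem \ref{thm-euclid}. We may assume that a smallest ball of the family is the unit ball about the origin.

Consider first a ball of the family with center $p$ and radius $r\ge2n$. It meets the unit ball, so $|p|\le r+1$. Let $e_1,\dots,e_n$ be the standard basis. One of the $2n$ points $y=\pm2\sqrt n\,e_i$ satisfies $\ip py\ge2|p|$. For this point,
\[
|p-y|^2\le|p|^2-4|p|+4n\le\max\{4n,\ r^2-2r-3+4n\}\le r^2.
\]
So these $2n$ points pierce all balls of the family of radius at least $2n$.

Divide the remaining balls into at most $1+\log(2n)/\log(1+c)$ classes, such that the radii in each class lie in an interval $[r,(1+c)r]$. The centers of the balls in one class form a set of diameter at most $2(1+c)r$. By Theorem \ref{thm-euclid}, this set is covered by at most $(\sqrt{3/2}-c)^n$ balls of radius $(1-c)(1+c)r\le r$. The centers of these covering balls pierce the whole class. Summing over the classes gives the required bound.
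\end{proof}

\end{document}
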